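# Singularities of mean curvature flow with bounded mean curvature in every dimension n ≥ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct an immersed sphere in $\mathbb R^{n+1}$ whose mean curvature flow becomes singular while its mean curvature stays bounded. We also construct such flows of embedded Lagrangian tori in $\mathbb C^2$ and of embedded symplectic spheres in $\mathbb{CP}^2$. The last example disproves the conjectured long-time existence of symplectic mean curvature flow in Kähler–Einstein surfaces of positive scalar curvature.

## 1. Introduction

At the first singular time $T<\infty$ of a closed mean curvature flow, the second fundamental form $A$ blows up. The *extension problem* [Ma, Open Problem 2.4.10] asks whether the mean curvature $H$ must blow up too. The best previous results are these.

* $H$ blows up for closed **embedded** surfaces in $\mathbb R^3$ (Li–Wang [LW]). It also blows up at Type I singularities, and for surfaces in $\mathbb R^3$ with Gaussian densities below $2$ (Le–Sesum [LS]).
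* $H$ can stay bounded for hypersurfaces of dimension $n\ge7$ (Stolarski [St], using solutions of Velázquez; see Liu [Liu] for compact examples).
* $H$ can stay bounded for Lagrangian flows of dimension $n\ge3$ (Stolarski–Su [SS]). For Lagrangian surfaces, $H$ blows up at every nondegenerate neck pinch (Lotay–Oliveira [LO2]).

To my knowledge, no finite-time singularity with bounded $H$ was known for surfaces, in any codimension, or for hypersurfaces of dimension $n\le6$. We construct flows with finite maximal time $T$ such that, for some $c>0$,

$$\sup_{t<T}\max|H|<\infty,\qquad \max|A|(\cdot,t)\ge \frac{c}{T-t}.\tag{$*$}$$

**Theorem A.** *For every $n\ge2$ there is a mean curvature flow of immersed spheres $S^n\to\mathbb R^{n+1}$ satisfying $(*)$. The origin is its only singular point. The tangent flow there is a static hyperplane of multiplicity two, and the blow-up at the curvature scale is a catenoid.*

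**Theorem B.** *There is a mean curvature flow of embedded Lagrangian tori in $\mathbb C^2$ satisfying $(*)$.*

Since $|H|=|A|$ for curves, Theorem A settles the extension problem for closed immersed hypersurfaces in every dimension. The Li–Wang theorem fails if either embeddedness or codimension one is dropped, and the density bound of Le–Sesum is sharp. The case of embedded hypersurfaces with $3\le n\le6$ is not decided here.

Our third result concerns a second problem. A surface in a Kähler surface is *symplectic* if its Kähler angle $\alpha$ satisfies $\cos\alpha>0$. In a Kähler–Einstein surface the flow preserves this condition and has no Type I singularities (see [CL, W]). In positive scalar curvature, Han and Li proved long-time existence near a holomorphic curve [HL1], and conjectured it for all symplectic surfaces [HL2, Introduction]. Finite-time neck pinches were known for Lagrangian flows in Ricci-flat surfaces [N, LO1, Sz].

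**Theorem C.** *For every $\eta>0$ there is an embedded symplectic sphere of degree two in $(\mathbb{CP}^2,g_{FS})$, with $\cos\alpha\ge1-\eta$, whose flow becomes singular at a time $T\le\eta$. The flow satisfies $(*)$, with $|H|\le\eta$.*

In Theorems B and C the tangent flow is a pair of transverse planes.

**Method.** Chen and Li [CL] weight a localized area integral by $1/v$, where $v=\cos\alpha$ is a positive solution of a Jacobi-type equation. The curvature term in that equation then enters their monotonicity formula with a favourable sign.

A similar favourable term appears here for $v=H+\mathrm{const}$. Its positivity comes from comparison with the cosine of the slope angle, which for $\mathbb R^3\subset\mathbb C^2$ is the Kähler angle. We use the logarithm of $v$, as in [FS], and localize at the scale of a neck. The resulting formula (Lemma 3) says that once $H$ is large on a thin neck, it stays large. So on a neck that eventually stops shrinking, $H$ was bounded all along. A limit of such flows is singular and keeps the bound.

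In codimension two we follow the same scheme, using an almost monotone average of the slope. Threshold arguments for rotationally symmetric flows go back to [AAG], and were used in [CS] to obtain multiplicity two at infinite time.

## 2. Three tools

**Control away from the origin.** Our initial data depend on a small number $\varepsilon_0$ and a parameter $\sigma$. As $\varepsilon_0\to0$ they converge, uniformly in $\sigma$, to a compact set $\Sigma_*$ that is a smooth embedded submanifold away from the origin. Away from the origin the convergence is smooth and has multiplicity one.

We use pseudolocality [CY, §7]: if the initial submanifold meets a small ball of radius $r_0$ in a single graph through its centre with $|A|\le1/r_0$, then $|A|\le1/(cr_0)$ in the concentric ball of radius $cr_0$ for $t\le(cr_0)^2$. Together with the standard local derivative estimates, this gives:

**(P)** *For each $d>0$ there is $t_d>0$ with the following property. On the part initially at distance at least $d$ from the origin, and for $t<\min(T,t_d)$, the flow is within $O(t)$ of its initial value in every $C^j$. The bounds are uniform in $\sigma$ and in small $\varepsilon_0$.*

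**Shooting.** Consider closed flows whose initial data depend continuously in $C^\infty$ on $\sigma\in[\sigma_0,\sigma_1]$, with maximal times $T(\sigma)$. Put $N(\sigma,t)=\max|H|$, and let $m(\sigma,t)$ be a continuous function on the relatively open set $\{t<T(\sigma)\}$. Call $\sigma$ **$(K,\delta)$-good** if $m(\sigma,\cdot)$ has a first zero $t_1<T(\sigma)$, with $t_1\le\delta$ and $N\le K$ on $[0,t_1]$.

**Lemma 1.** *Suppose that $m(\sigma,0)\ge0$ for all $\sigma$, that $m(\sigma_0,0)=0$, and that $N(\sigma_0,0)\le K<N(\sigma_1,0)$. Suppose also that every $(2K,2\delta)$-good $\sigma$ is $(K,\delta)$-good and has $m<0$ just after $t_1$. Then for some $\sigma$ we have $T(\sigma)\le\delta$, with $m>0$ and $N\le K$ on $[0,T(\sigma))$.*

*Proof.* The set $G$ of $(K,\delta)$-good parameters contains $\sigma_0$ but not $\sigma_1$. If $\sigma\in G$, the sign change of $m$ shows that nearby parameters are $(2K,2\delta)$-good. Hence $G$ is relatively open.

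So there are $\sigma_i\in G$ with $\sigma_i\to\sigma\notin G$ and $t_1(\sigma_i)\to t_\infty\le\delta$. If $t_\infty<T(\sigma)$, then $m(\sigma,t_\infty)=0$ and $N(\sigma,\cdot)\le K$ on $[0,t_\infty]$. This would give $\sigma\in G$. Therefore $T(\sigma)\le t_\infty$, and $N(\sigma,\cdot)\le K$ on $[0,T(\sigma))$. Since $\sigma\notin G$, the function $m(\sigma,\cdot)$ has no zero. ∎

The sign change will come from a standard Sturm-type argument.

**Lemma 2.** *Let $f$ be a smooth solution of $f_t=af_{xx}+bf_x+cf$ on $[-l,l]\times[0,t_2]$, with smooth coefficients and $a>0$. Assume that $f$ is even in $x$, that $f(\pm l,t)<0$, and that $\{f(\cdot,0)>0\}$ is an interval or empty. If $f(0,t_1)=0$, then $f(\cdot,t_1)\le0$, and $f(0,t)<0$ for $t>t_1$.*

*Proof.* We claim that $f(x,t)<0<f(x',t)$ never holds with $0\le x<x'$. This is clear for $t=0$. For $t>0$, the maximum principle and evenness would join these two points to the initial line by paths in $[0,l]\times[0,t]$, on which $f<0$ and $f>0$ respectively. The initial endpoints are in the opposite order, so the paths would meet. This proves the claim.

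Suppose $f(x',t_1)>0$ for some $x'>0$. If $t_1=0$, then $f(0,t_1)>0$ by hypothesis. If $t_1>0$, the claim gives $f\ge0$ on $[-x',x']$ for $t$ near $t_1$, and the strong maximum principle gives $f(0,t_1)>0$. Both are impossible, so $f(\cdot,t_1)\le0$. The last assertion follows from the strong maximum principle. ∎

## 3. A weighted monotonicity formula

Let $(\bar r(\xi),\bar z(\xi))$ be the arclength-parametrized profile of the $n$-dimensional catenoid:
$$\bar r'=\cos\bar\theta,\qquad \bar z'=\sin\bar\theta,\qquad \bar\theta'=-(n-1)\frac{\sin\bar\theta}{\bar r},\qquad (\bar r,\bar z,\bar\theta)(0)=(1,0,\tfrac\pi2).$$
Put $d\mu=\bar r^{\,n-1}d\xi$, $B=(n-1)\bar r'/\bar r$ and $Q=|A|^2$.

The Jacobi operator $\mathcal J=\partial_\xi^2+B\partial_\xi+Q$ annihilates the dilation field $\bar z\cos\bar\theta-\bar r^{\,2-n}$. This even function equals $-1$ at $0$ and is positive for large $|\xi|$. We can therefore fix $S$, with $\bar r(S)>3$, such that the first Dirichlet eigenvalue $-\lambda$ of $-\mathcal J$ on $[-S,S]$ is negative. Let $\varphi$ be the first eigenfunction, with $\int\varphi^2d\mu=1$. Put $c_0=4n+1$.

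**Lemma 3.** *There are $\eta_0>0$ and $\Lambda>\log c_0$, depending only on $n$, with the following property. Let $v\ge1$ solve*
$$v_\tau=v_{\xi\xi}+\beta v_\xi+q\,(v-c_0)\tag{1}$$
*for $|\xi|\le S$, where $|\beta-B|+|q-Q|\le\eta_0$. Then*
$$W(\tau)=\int\varphi^2\log v\,d\mu$$
*satisfies $W'>0$ whenever $W\ge\Lambda$.*

*Proof.* Put $f=\log v$. Integration by parts gives
$$W'=\int\Big(\varphi^2f_\xi^2-2\varphi\varphi'f_\xi+(\beta-B)\varphi^2f_\xi+q\varphi^2-c_0q\frac{\varphi^2}{v}\Big)d\mu .$$
For $0<a<1/2$ we have
$$2\varphi\varphi'f_\xi\le(1-2a)\varphi^2f_\xi^2+\frac{\varphi'^2}{1-2a},\qquad \eta_0|f_\xi|\le af_\xi^2+\frac{\eta_0^2}{4a}.$$
Also $\int(Q\varphi^2-\varphi'^2)\,d\mu=\lambda$. Choosing first $a$ and then $\eta_0$ small, we obtain
$$W'\ge\frac\lambda2+a\int\varphi^2f_\xi^2\,d\mu-C_1\int\frac{\varphi^2}{v}\,d\mu.\tag{2}$$
If the middle term is at least $C_1$, then $W'>0$, because $v\ge1$.

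Otherwise, note that $\varphi(f-W)$ is orthogonal to $\varphi$. The gap between the first two eigenvalues gives
$$\int\varphi^2(f-W)^2d\mu\le C\int\varphi^2f_\xi^2\,d\mu\le C'.$$
For $W>0$, Chebyshev's inequality then gives $\int\varphi^2v^{-1}d\mu\le e^{-W/2}+4C'/W^2$. So the right side of (2) is positive when $W$ is large. ∎

## 4. Proof of Theorem A

The constant $K\ge n+1$ will be chosen depending only on $n$. Then $\varepsilon_0$ is taken small depending on $K$. The symbols $O(\cdot)$ and $o(1)$ refer to $\varepsilon_0\to0$ with $K$ fixed. Constants denoted by $C$ depend **only on $n$**.

### 4.1 Setup

Our hypersurfaces lie in $\mathbb R^n\times\mathbb R$ and are invariant under $O(n)$ and under $z\mapsto-z$. The flow preserves these symmetries. Parametrize the profile $(r,z)$ by signed arclength $s$ from the *waist* $(\varepsilon(t),0)$, with $(r_s,z_s)=(\cos\theta,\sin\theta)$ and $\theta=\pi/2$ at $s=0$. For the normal $(-\sin\theta,\cos\theta)$,
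$$H=\theta_s+(n-1)\frac{\sin\theta}r,\qquad (r^{n-1}\sin\theta)_s=Hr^{n-1}r_s.\tag{3}$$
Both $H$ and $\cos\theta$ solve
$$(\partial_t-\Delta)f=|A|^2f.\tag{4}$$
Let $m=H|_{s=0}=-\varepsilon'$, and let $M^+$ be the half $s\ge0$.

Fix $R>\bar r(S)$ and smooth nonincreasing cutoffs $\zeta,\chi$. Here $\zeta=1$ on $(-\infty,R]$ and $\zeta=0$ on $[R+1,\infty)$, while $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac13,\infty)$. For $\sigma\in[n,n+2K]$, define the initial profile over $\varepsilon_0\le r\le\frac12$ by $z(\varepsilon_0)=0$ and
$$\sin\theta=Y(r):=-r+\chi(r)\,r^{1-n}\Big(\varepsilon_0^{n-1}+\varepsilon_0^n+\sigma\int_{\varepsilon_0}^r\zeta(y/\varepsilon_0)\,y^{n-1}dy\Big).$$
Then $Y(\varepsilon_0)=1$, and
$$H=Y'+(n-1)\frac Yr=-n+\sigma\zeta(r/\varepsilon_0)+O(\varepsilon_0^{n-1})\,\chi'(r).\tag{5}$$
On $[\varepsilon_0,2\varepsilon_0]$ we have $Y\ge -r$, and $Y'<0$ wherever $Y\ge1$. On $[2\varepsilon_0,\frac12]$ we have $|Y|\le\frac12+o(1)$. Thus $|Y|<1$ for $r>\varepsilon_0$, and the profile is well defined.

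Call this part $\Omega$. It is a fixed subset of the domain of the normal flow. Near $r=\frac12$ the profile is an arc of a unit circle centred on the axis. Continue it along that circle to the south pole, and reflect in $z=0$. The result is smooth at the waist, where it solves the ODE (3) with constant $H$.

We obtain immersed spheres depending continuously on $\sigma$. As $\varepsilon_0\to0$, the half $M^+$ converges uniformly, and smoothly away from the origin, to the unit sphere centred at $P=(0,-1)$. So (P) applies, with $\Sigma_*$ a pair of tangent spheres.

By (5), $m(\sigma,0)=\sigma-n$ and $N(n,0)\le K<N(n+2K,0)$. Also, the initial set $\{H>0\}$ is an interval of the profile or is empty.

Let $F$ be the position vector. The function $|F-P|^2+2nt$ solves the heat equation on $M^+$. Its inward derivative at the waist is $2$, so its maximum is attained at $t=0$. At the waist it is at least $1+2nt$. Hence
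$$T=o(1).\tag{6}$$

### 4.2 Geometry under a bound on H

Put $r_K=1/(4K)$. The *neck* at time $t$ is the component of $\{r\le r_K\}$ containing the waist. Put $\xi=s/\varepsilon(t)$.

**Lemma 4.** *Suppose $|H|\le2K$ and $m\ge0$ on $[0,t_1]$. For small $\varepsilon_0$, the following hold on $[0,t_1]$.*

1. *On any fixed $\xi$-interval, $(r/\varepsilon,z/\varepsilon,\theta,\varepsilon\theta_s)=(\bar r,\bar z,\bar\theta,\bar\theta')+O(\varepsilon)$.*
2. *Each half of the neck is a graph over $\varepsilon\le r\le r_K$, with $|\sin\theta-(\varepsilon/r)^{n-1}|\le Kr$.*
3. *Outside the neck, $H=-n+o(1)$ and $|A|\le C$. Everywhere, $|A|\le n/\varepsilon$.*
4. *We have $\cos\theta\ge0$ on $\Omega$, and $\cos\theta\ge\frac12$ on $\Omega\cap\{\xi\ge S\}$.*

*Proof.* We have $\varepsilon\le\varepsilon_0$. After rescaling, (3) is the catenoid ODE with forcing $\varepsilon H$. This gives part 1.

In particular, $r$ increases along $M^+$ from $\varepsilon$ to beyond $2\varepsilon$. As long as $r$ increases, integrating (3) gives the inequality in part 2. For $2\varepsilon\le r\le r_K$ that inequality implies $|\sin\theta|\le3/4$, so $r$ keeps increasing. This proves part 2.

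By (6), every point moves a distance $o(1)$. So the initial component of $\{r\le r_K/2\}$ containing the waist stays inside the neck. By (P), everything outside the neck is therefore smoothly $o(1)$-close to $\Sigma_*$. In the neck, $|\sin\theta|/r\le1/\varepsilon$ and $|\theta_s|\le(n-1)/\varepsilon+2K$. Parts 3 and 4 follow. ∎

### 4.3 The a priori estimate

**Proposition 5.** *There is $K_0=K_0(n)$ such that, for every $K\ge n+1$ and all sufficiently small $\varepsilon_0$, the following holds. If $t_1<T$ is the first zero of $m$ and $|H|\le2K$ on $[0,t_1]$, then $|H|\le K_0$ on $[0,t_1]$, and $m<0$ just after $t_1$.*

*Proof.* **Sign at time $t_1$.** Apply Lemma 2 to $H$ on the union of $\Omega$ and its reflection. With Lemma 4(3), it gives $H(\cdot,t_1)\le0$, and $m<0$ just after $t_1$.

**Lower bound.** By (5) and Lemma 4(4), $H+4n\cos\theta\ge0$ on $\Omega$ at $t=0$. This function equals $m\ge0$ at the waist, and it is positive at the outer end of $\Omega$. By (4) and the maximum principle, it stays nonnegative. Hence, everywhere on $[0,t_1]$,
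$$v:=H+c_0\ge1 .$$

**Bound near the waist.** Put $\tau=\int_0^t\varepsilon^{-2}dt$, and let $\tau_1$ correspond to $t_1$. Along the normal flow, $\partial_ts=-\int_0^sH\theta_s\,ds$. Hence $\varepsilon^2\partial_t\xi=O(\varepsilon)$ for $|\xi|\le2S$. In the coordinates $(\xi,\tau)$, equation (4) becomes (1), with
$$\beta=(n-1)\frac{\varepsilon\cos\theta}{r}-\varepsilon^2\partial_t\xi=B+o(1),\qquad q=\varepsilon^2|A|^2=Q+o(1).$$
Since $H(\cdot,t_1)\le0$, we have $W(\tau_1)\le\log c_0<\Lambda$. Lemma 3 forces
$$W<\Lambda\quad\text{on }[0,\tau_1].\tag{7}$$

At $\tau=0$ we have $v=\sigma-n+c_0$ for $|\xi|\le S$. So (7) gives $\sigma\le C$, and then $N\le C$ at $\tau=0$.

Regard (1) as a homogeneous linear equation for $v$, with zeroth-order coefficient $q(1-c_0/v)$. Its coefficients are bounded by $C$ for $|\xi|\le2S$. The parabolic Harnack inequality and (7) give
$$\max_{|\xi|\le S}v(\cdot,\tau)\le C\min_{|\xi|\le S}v(\cdot,\tau+1)\le Ce^\Lambda\qquad(1\le\tau\le\tau_1-1).\tag{8}$$

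**Global bound.** By (4) and Lemma 4(3), $N$ grows by a factor of at most $e^{n^2}$ per unit of $\tau$. This finishes the proof if $\tau_1\le2$.

Otherwise, this growth bound and (8) give a constant $C_2=C_2(n)$ such that $H\le C_2$ everywhere at $\tau=0$, and on $\{|\xi|\le S,\ \tau\le\tau_1-1\}$. Compare $H$ with $2C_2\cos\theta$ on $\Omega\cap\{\xi\ge S\}$, using (4) and Lemma 4(3),(4). This gives $H\le2C_2$ everywhere for $\tau\le\tau_1-1$. We also have $H\ge-4n$. The growth bound covers the last unit of $\tau$. None of these bounds depends on $K$. ∎

### 4.4 Conclusion

Take $K=\max(K_0,n+1)$, $\delta=1$ and $\varepsilon_0$ small. By (6) and Proposition 5, Lemma 1 gives a flow with $m>0$ and $|H|\le K$ on its whole finite interval of existence.

Lemma 4 holds on $[0,T)$, and $|A|$ is unbounded. Therefore $\varepsilon(t)\downarrow0$. Since $|\varepsilon'|\le K$, we get $\varepsilon\le K(T-t)$. At the waist $|A|\ge1/\varepsilon$, which proves $(*)$. Lemma 4(1) identifies the blow-up at scale $\varepsilon$ as the catenoid.

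In the neck, for $r\ge2\varepsilon$, Lemma 4 gives
$$|dz/dr|\le2(\varepsilon/r+Kr),\qquad |z|\le C\big(\varepsilon\log(r/\varepsilon)+r^2\big),\qquad |A|\le C/r .$$
So the origin is the only singular point. Since $\varepsilon=o(\sqrt{T-t})$, both sheets converge under parabolic rescaling to $\{z=0\}$, locally in $C^1$ away from the origin. The neck has area at most $Cd^n$ in $\{r\le d\}$, so no area concentrates at the origin. The tangent flow is the static hyperplane with multiplicity two. ∎

## 5. Proofs of Theorems B and C

### 5.1 Reduction to one equation

Let $k\in\{0,1\}$. Give $\mathbb C^2$ the metric $|dz|^2/D-k|\bar z\cdot dz|^2/D^2$, where $D=1+k|z|^2$. For $k=1$ this is an affine chart of $\mathbb{CP}^2$. A real curve $(\gamma_1,\gamma_2)$ generates the surface
$$\{(e^{i\vartheta}\gamma_1,\ e^{-i\vartheta}\gamma_2):\vartheta\in\mathbb R\}.$$
The flow preserves this form, because it commutes with the circle action and with complex conjugation. For $k=0$, a fixed orthogonal map carries the surface to $\{(\gamma_1+i\gamma_2)(\cos\vartheta,\sin\vartheta)\}$, which is Lagrangian (compare [N, LO1]).

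We describe the surface by the curve $\Gamma$ traced by
$$x+iu=\rho e^{i\psi}=\tfrac14(\gamma_1+i\gamma_2)^2 .$$
Thus $\rho=|z|^2/4$ and $u=z_1z_2/2$. Distinct points of the $(x,u)$-plane correspond to distinct orbits. The real slice is orthogonal to the orbits and has metric
$$\frac{dx^2+du^2+4k\rho^{-1}(x\,du-u\,dx)^2}{\rho D^2}.$$
The orbits have length $2\pi(4\rho+16ku^2)^{1/2}/D$. So a graph $u(x)$, with slope $p=u_x$, generates area $2\pi\int\mathcal L\,dx$, where
$$\mathcal L=2D^{-2}(1+4k\rho\sin^2\psi)^{1/2}\big(1+p^2+4k\rho(p\cos\psi-\sin\psi)^2\big)^{1/2}.$$
By the first variation formula, the flow is
$$U:=u_t=\frac{\rho D^5\mathcal L}{4(1+4k\rho\sin^2\psi)}\Big(\frac{d}{dx}\mathcal L_p-\mathcal L_u\Big),$$
and
$$|H|^2=\frac{U^2}{\rho D\,\big(1+p^2+4k\rho(p\cos\psi-\sin\psi)^2\big)}.$$

Call a function *regular* if it is smooth in $(\rho,\psi,p)$ up to $\rho=0$. If $g$ is regular, then so are $\partial_x(\rho g)$ and $\partial_u(\rho g)$. Now $\mathcal L-2\sqrt{1+p^2}$ is $\rho$ times a regular function. Hence the flow has the form
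$$u_t=a\,u_{xx}+b,\qquad a/\rho\text{ and }b/\rho\text{ regular},\qquad (a/\rho)|_{\rho=0}=\frac1{1+p^2}.\tag{9}$$
Moreover $b=0$ when $p=0$, because the curves $z_1z_2=\text{const}$ are holomorphic and hence minimal.

For $|p|\le\frac12$ and small $\rho$, it follows that
$$\tfrac12\rho\le a\le2\rho,\qquad |b|\le C\rho,\qquad \tfrac12|U|\le\sqrt\rho\,|H|\le2|U|.\tag{10}$$
Differentiating (9) in $t$ gives
$$U_t=aU_{xx}+(a_pu_{xx}+b_p)U_x+(a_uu_{xx}+b_u)U.$$
Here $a_u,b_u=O(1)$ and $a_p,b_p=O(\rho)$, while $|u_{xx}|\le C(|U|+\rho)/\rho$. Therefore
$$|U_t-aU_{xx}|\le C(|U|+\rho)\big(|U_x|+|U|/\rho\big).\tag{11}$$

### 5.2 Initial data

Choose a smooth curve $\Gamma_*$, symmetric under $x\mapsto-x$, which near the origin is the graph of $u_*=\kappa x^2/2$ with $\kappa>0$.

* For $k=0$, let $\Gamma_*$ be a closed convex curve.
* For $k=1$, let $\Gamma_*$ be the entire graph of $u_*=\kappa x^2\zeta(x)/2$.

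In this section $\zeta$ is an even cutoff, nonincreasing in $|x|$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $k=1$, the two ends of the surface lie in the lines $z_2=0$ and $z_1=0$. We close them smoothly by adding their points at infinity.

Let $\Sigma_*$ be the resulting surface, and let $U_*$ be the right side of (9) evaluated on $u_*$. For small $x\ge0$, the function $U_*$ is smooth and equals $\kappa x+O(x^2)$. Hence $\Sigma_*\setminus\{0\}$ has bounded mean curvature $H_*$. **Fix any $K>\sup|H_*|$.** From now on, constants $C$ depend only on $\Gamma_*$ and $K$.

Fix $x_0$ so small that (10) and (11) hold for $\rho\le5x_0$, and that on $[0,2x_0]$
$$u_*=\tfrac12\kappa x^2,\qquad u_*'\le\tfrac14,\qquad U_*'>0,\qquad \tfrac34\kappa x\le U_*\le\tfrac54\kappa x .$$
For $\sigma\in[0,3K]$, solve the following ODE on $|x|\le2x_0$:
$$a\,u_{xx}+b=U_0(x):=\big(1-\zeta(x/\sqrt{\varepsilon_0})\big)U_*(x)-\sigma\sqrt{\varepsilon_0}\,\zeta(x/\sqrt{\varepsilon_0}),\qquad u(0)=\varepsilon_0,\quad u_x(0)=0.$$
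The function $U_0$ is smooth, even and nondecreasing in $|x|$, and $|U_0'|\le C$.

We check that the solution exists and tends to $u_*$. Any graph with $u(0)=\varepsilon>0$ and $|p|\le\frac12$ satisfies
$$\tfrac12(|x|+\varepsilon)\le\rho\le2(|x|+\varepsilon).\tag{12}$$
For $|x|\le2\sqrt{\varepsilon_0}$, this gives $|u_{xx}|\le C\sqrt{\varepsilon_0}/(|x|+\varepsilon_0)$, and so $|p|\le C\sqrt{\varepsilon_0}\log(1/\varepsilon_0)$. For $x\ge2\sqrt{\varepsilon_0}$, the difference $y=u-u_*$ satisfies $|y''|\le C(|y|/x+|y'|)$. At $x=2\sqrt{\varepsilon_0}$ we have $|y|/x+|y'|=o(1)$. Gronwall's inequality, applied to the running supremum of $|y'|$, gives $y\to0$ in $C^1$. The convergence is smooth away from $0$.

Join this graph to $\Gamma_*$ using a fixed even cutoff on $x_0\le|x|\le2x_0$. For $k=0$, the curve does not surround the origin and generates an embedded torus. For $k=1$, it generates an embedded sphere. This sphere has degree two, since it meets the line at infinity positively in two points. In both cases (P) applies.

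The *waist* is the point $(0,\varepsilon(t))$ of the evolving curve, with $\varepsilon(0)=\varepsilon_0$. It cannot reach the origin while the surface is immersed. Let $m$ be its signed speed, which has the sign of $-\varepsilon'$.

Then $m(\sigma,0)\ge0$ and $m(0,0)=0$. By (10), $N(3K,0)>K$. For $\sigma=0$ we have $|H|\le C\sqrt{|x|}$ near the waist, and $H\to H_*$ elsewhere. Hence $N(0,0)\le K$ for small $\varepsilon_0$.

### 5.3 The a priori estimate

**Proposition 6.** *If $\delta$ is small, and $\varepsilon_0$ is small depending on $\delta$, then every $(2K,2\delta)$-good $\sigma$ is $(K,\delta)$-good, and $m<0$ just after $t_1$.*

*Proof.* We work on $[0,t_1]$, where $|H|\le2K$ and $\varepsilon'\le0$. We choose the constants $x_1,C_*,x_2,\delta,\varepsilon_0$ in this order.

**Step 1: the graph and the sign change.** By symmetry, $p=0$ at the waist. As long as $|p|\le\frac12$, (9) and (10) give
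$$|U|\le4K\sqrt\rho,\qquad |u_{xx}|\le C\rho^{-1/2},\qquad |p|\le C\sqrt{|x|}.\tag{13}$$
So for a small $x_1\le\min(x_0,1/10)$, the arc through the waist is a graph over $|x|\le x_1$, on which (10)–(13) hold.

Points move a distance at most $4K\delta$. By (P), for small $\delta$ and $\varepsilon_0$,
$$\tfrac23\kappa|x|\le U\le2\kappa|x|,\qquad |U_x|\le C\qquad\text{for }x_1/2\le|x|\le x_1.\tag{14}$$
Lemma 2, applied to $-U$, shows that $m<0$ just after $t_1$.

**Step 2: a modulus of continuity.** We claim that, for $|x|\le x_1$,
$$|U(x,t)-\varepsilon'(t)|\le C_*|x|\log(1/|x|).\tag{15}$$
We use Kruzhkov's doubling of variables (see [AC]). On $[-x_1,x_1]^2\times[0,t_1]$, put
$$Z=U(x,t)-U(y,t)-C_*d\log(1/d),\qquad d=|x-y|.$$
For large $C_*$ we have $Z\le0$ on the parabolic boundary, by (13), (14) and $|U_0'|\le C$.

At a positive maximum we would have $d>0$ and
$$|U_x(x)|=|U_x(y)|\le C_*\log(1/d),\qquad U_{xx}(x)\le-C_*/d,\qquad U_{xx}(y)\ge C_*/d.$$
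By (13), the right side of (11) is at most $C\sqrt\rho\,|U_x|+C$. Since $\rho(x)+\rho(y)\ge d$, we get
$$0\le Z_t\le-C_*\,\frac{\rho(x)+\rho(y)}{d}\Big(\frac12-C\sqrt d\log\frac1d\Big)+C\le-\frac{C_*}4+C,$$
provided $x_1$ is small. This is false for large $C_*$. So $Z\le0$, which gives (15).

**Step 3: a one-sided bound.** We claim that, for $|x|\le x_1$,
$$U\le4\kappa|x|.\tag{16}$$
Let $g=4\kappa(x-x^{3/2})+h$, where $0<h\le\varepsilon(t_1)$. Then $U<g$ on the parabolic boundary of $[0,x_1]\times[0,t_1]$.

At a first contact point we have $|U|\le C\rho$, $|U_x|\le C$ and $U_{xx}\le-3\kappa x^{-1/2}$. So (11) gives
$$0\le U_t\le\rho\,\big(C-\tfrac32\kappa x^{-1/2}\big),$$
which is impossible for small $x_1$. Letting $h\to0$ proves (16).

**Step 4: $t_1\le\delta$.** On $[2\sqrt{\varepsilon_0},x_1]$, let $g=\frac\kappa4(x+x^{3/2})-\varepsilon_0^{2/5}$. Then $U>g$ at $t=0$ and at $x=x_1$. The same holds at $x=2\sqrt{\varepsilon_0}$, because there $U=O(\sqrt{\varepsilon_0}\log(1/\varepsilon_0))$ by (13) and (15).

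At a first contact point we have $|U|\le Cx^{4/5}$, $|U_x|\le C$ and $x\le\rho\le4x$. So (11) gives
$$0\ge U_t\ge\tfrac3{32}\kappa x^{1/2}-Cx^{3/5},$$
which is impossible for small $x_1$. Hence $U\ge\kappa x/4-\varepsilon_0^{2/5}$ on this interval.

By (16), $u_{xx}\le C$. For fixed $x\in(0,x_1]$, it follows that
$$Cx^2\ge u(x,t_1)-\varepsilon(t_1)\ge \tfrac14\kappa x\,t_1-o(1)\qquad(\varepsilon_0\to0).$$
So $t_1\le Cx+o(1)$. Choose $x$ with $Cx\le\delta/2$, and then take $\varepsilon_0$ small.

**Step 5: the speed of the waist.** We claim that, for small $\varepsilon_0$,
$$|\varepsilon'|\le \tfrac16K\sqrt\varepsilon\quad\text{on }[0,t_1].\tag{17}$$
Suppose this fails at $t_0$. Put
$$\varepsilon_1=\varepsilon(t_0),\qquad \ell=\log(1/\varepsilon_1),\qquad L=\sqrt{\varepsilon_1/\ell},$$
and consider the mean slope
$$J(t)=\frac{u(L,t)-\varepsilon(t)}L=\int_0^L\Big(1-\frac xL\Big)u_{xx}\,dx.$$
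By (13) and (16), for $t\in[t_0,t_1]$,
$$J'\le4\kappa+4K\sqrt{\varepsilon_1}/L\le C\sqrt\ell.\tag{18}$$
By (9), (10) and (15), $u_{xx}=\varepsilon'/a+O(\log(1/x))$. Hence
$$J=\varepsilon'I+O(\sqrt{\varepsilon_1\ell}),\qquad I(t)=\int_0^L\Big(1-\frac xL\Big)\frac{dx}a .\tag{19}$$
We have $(x+\varepsilon)/4\le a\le4(x+\varepsilon)$, and $\ell$ is large. So $\ell/10\le I\le7\ell$ whenever $\varepsilon_1^2\le\varepsilon\le\varepsilon_1$.

Let $t_2=\min(t_1,\ t_0+600\sqrt{\varepsilon_1}/K)$. For $t\in[t_0,t_2]$, (18) and (19) give
$$\varepsilon'(t)I(t)\le\varepsilon'(t_0)I(t_0)+O(\sqrt{\varepsilon_1\ell})\le-\frac K{60}\sqrt{\varepsilon_1}\,\ell+O(\sqrt{\varepsilon_1\ell}).$$
Therefore, as long as $\varepsilon(t)\ge\varepsilon_1^2$,
$$\varepsilon'(t)\le-\frac K{600}\sqrt{\varepsilon_1}.\tag{20}$$
Together with $|\varepsilon'|\le4K\sqrt\varepsilon$, this gives $\varepsilon(t)\ge\varepsilon_1/2400^2>\varepsilon_1^2$. By continuity, (20) holds on all of $[t_0,t_2]$.

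If $t_2=t_1$, this contradicts $\varepsilon'(t_1)=0$. Otherwise it gives $\varepsilon(t_2)\le0$, which is also impossible. This proves (17).

**Step 6: the bound on $H$.** By (10), (12), (15) and (17),
$$|H|\le\frac{\sqrt2}3K+2C_*\sqrt{|x|}\log\frac1{|x|}\le K\qquad\text{for }|x|\le x_2,$$
if $x_2$ is small. On the rest of the surface, (P) and $\sup|H_*|<K$ give $|H|\le K$ for small $\delta$ and $\varepsilon_0$. ∎

### 5.4 Conclusion

Lemma 1 gives a flow with $T\le\delta$, $\varepsilon'<0$ and $|H|\le K$. The graph description and (13) hold on $[0,T)$. Outside any fixed small neighbourhood of the origin, the flow is smoothly close to $\Sigma_*$ if $\delta$ and $\varepsilon_0$ are small. Hence the surfaces stay embedded.

On the graphical part, $|A|\le C\rho^{-1/2}$. Indeed, let $X$ be the Killing field of the circle action. The components of $A$ involving the orbit direction are bounded by $|\nabla X|/|X|\le C\rho^{-1/2}$, and $H$ then determines the remaining component.

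Since $|A|$ is unbounded, $\varepsilon(t)\downarrow0$. Integrating $|\varepsilon'|\le4K\sqrt\varepsilon$ gives $\sqrt\varepsilon\le2K(T-t)$. The waist orbit is a geodesic of the surface, and its ambient curvature is comparable to $\varepsilon^{-1/2}$. This proves $(*)$.

By (13), $|u-\varepsilon|\le C|x|^{3/2}$ and $|p|\le C|x|^{1/2}$. So the blow-up at scale $\sqrt\varepsilon$ is $\{z_1z_2=2\}$. Since $\varepsilon=o(T-t)$, the tangent flow is $\{z_1z_2=0\}$.

For $k=0$, this proves Theorem B.

For $k=1$, recall that $b=0$ when $p=0$. So $\sup|H_*|\to0$ as $\kappa\to0$, and for small $\kappa$ we may take $K=\eta$ and $\delta\le\eta$. The tangent plane of the initial surface is spanned by $X$ and $\partial_x+p\,\partial_u$, and it is complex where $p=0$. The initial slope vanishes for $|x|\ge2$. On bounded sets, the slice metric is uniformly comparable to a conformally Euclidean one. Hence the initial Kähler angle is $O(\sup|p|)$, which is as small as we wish for small $\kappa$ and $\varepsilon_0$. This proves Theorem C. ∎
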